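# A Toda theorem for the first-order theory of the reals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a sentence of length $L$ with $w$ blocks of real quantifiers can be decided in randomized time $L^{O(w^2)}$ with one fixed oracle in $\mathsf{PP}^{\mathsf{PP}}$. Hence the whole real polynomial hierarchy lies in the third level of the counting hierarchy. The previous bounds were level $9w+17$ for $w$ blocks and level 4 for the existential theory. For Tarski's full decision problem, the exponential-space bound of 1986 improves to a fixed level of the exponential-time counting hierarchy.

## 1. Introduction

Let $\mathrm{Th}(\mathbb R)$ be the set of true first-order sentences about $(\mathbb R,0,1,+,-,\times,<)$. Let $\Sigma_w\mathbb R$ be the class of languages that reduce in polynomial time to its fragment with $w$ alternating quantifier blocks, the first existential. Thus $\Sigma_1\mathbb R=\exists\mathbb R$. The counting hierarchy is defined by $\mathsf C_0\mathsf P=\mathsf P$ and $\mathsf C_{k+1}\mathsf P=\mathsf{PP}^{\mathsf C_k\mathsf P}$.

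Toda [Tod] proved that one level of counting absorbs any constant number of Boolean quantifier alternations. We consider two questions.

1. Does a fixed number of counting levels absorb real quantifier alternations?
2. Is $\mathrm{Th}(\mathbb R)$ complete for exponential space, or does it have a better upper bound?

### Previous results

- Ben-Or, Kozen and Reif [BKR] placed $\mathrm{Th}(\mathbb R)$ in $\mathsf{EXPSPACE}$; see also Renegar [Ren]. To my knowledge no smaller standard class was known to contain it. It is hard for exponential time with linearly many alternations (Berman [Ber]).
- Canny [Can] proved $\exists\mathbb R\subseteq\mathsf{PSPACE}$. The same bound holds for each $\Sigma_w\mathbb R$ [Ren].
- Andrews, Garg and Schost [AGS] placed Hilbert's Nullstellensatz in the counting hierarchy.
- Meiburg's recent manuscript [Mei] gives the best bounds over the reals:
$$\exists\mathbb R\subseteq\mathsf{BPP}^{\mathsf C_3\mathsf P}\subseteq\mathsf C_4\mathsf P,\qquad \Sigma_w\mathbb R\subseteq \mathsf C_{9w+17}\mathsf P\quad\text{for fixed }w.$$
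It also reports a concurrent proof by OpenAI of containment in the counting hierarchy, with $\exists\mathbb R\subseteq\mathsf C_{26}\mathsf P$.
- Basu and Zell [BZ] proved an analogue of Toda's theorem for Blum–Shub–Smale machines. Their oracle computes Betti numbers, which is $\mathsf{PSPACE}$-hard, so it gives no Boolean bound below $\mathsf{PSPACE}$.

### New results

**Theorem 1.** There is a randomized algorithm with an oracle in $\mathsf C_2\mathsf P=\mathsf{PP}^{\mathsf{PP}}$ that decides every prenex sentence over $\mathbb R$ of length $L$ with $w\ge1$ blocks in time $L^{O(w^2)}$, with error at most $1/3$. The oracle and the implied constant do not depend on $w$.

Since $\mathsf{BPP}\subseteq\mathsf{PP}$ relativizes, the first question has a positive answer.

**Corollary 2.** $\ \bigcup_w\Sigma_w\mathbb R\subseteq\mathsf{BPP}^{\mathsf C_2\mathsf P}\subseteq\mathsf C_3\mathsf P$.

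This improves the known bound for every $w$, including $w=1$. For an arbitrary sentence, pass to prenex form, use $w\le L$, and pad. In the next statement oracle queries may be exponentially long.

**Corollary 3.** $\ \mathrm{Th}(\mathbb R)\in\mathsf{BPEXP}^{\mathsf C_2\mathsf P}\subseteq\mathsf{EXP}^{\mathsf C_3\mathsf P}$. In particular:

- $\mathrm{Th}(\mathbb R)$ is not $\mathsf{EXPSPACE}$-complete unless $\mathsf{EXPSPACE}=\mathsf{EXP}^{\mathsf C_3\mathsf P}$.
- If $\mathsf P=\mathsf{PP}$, then $\mathrm{Th}(\mathbb R)\in\mathsf{EXP}$.

The exact complexity of $\mathrm{Th}(\mathbb R)$ remains open, since a gap to Berman's lower bound remains.

### Method and credit

We start from the key idea of Koiran and Perifel [KP], which builds on [ABKM, Bür]. Interpolation on exponentially many nodes needs only a constant number of nested sums and products, so it can be carried out in the counting hierarchy. We use this twice. Interpolation recovers symmetric functions of the solutions of a polynomial system from easy evaluations. Lagrange basis polynomials then select a single solution.

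The formal homotopy in Section 6 comes from [AGS, Mei]. From [Mei] we also take the use of one homotopy for a whole computation, integer labels for real roots, and randomized sign reconstruction. We prove the versions we need and rely on no theorem of those preprints.

Two ingredients are new.

- **Alternation.** The value of a polynomial game with any number of moves is a critical value of one explicit Lagrangian. This gives a single finite system containing winning moves for all rounds, so the algorithm need not eliminate blocks one after another.
- **Names.** We rank all complex solutions in two conjugate directions. A solution is real exactly when its two ranks agree. Real solutions can therefore be selected by a sum, and Toda's argument runs inside that sum at no extra level.

## 2. Preliminaries

Arithmetic circuits are division-free, with constants $0,\pm1$. The integer $2^{2^k}$ has a circuit of size $O(k)$. Write $\|f\|$ for the sum of the moduli of the coefficients of $f$.

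Call $f$ *moderate* if $\deg f$ and $\log\|f\|$ are at most $2^{\mathrm{poly}}$. Polynomial-size circuits compute moderate polynomials. Sums and products of $2^{\mathrm{poly}}$ uniformly moderate polynomials are moderate. All our bounds have absolute constants, which are built into the algorithm.

We use quantifier elimination only for its size bounds.

**Fact A** ([BPR, Theorem 14.16]). Consider a prenex formula with $\ell$ free variables and $m\geq 1$ blocks of sizes $k_1,\dots,k_m$. Suppose its polynomials have degree at most $d\ge2$ and integer coefficients of at most $\beta$ bits. Put $E=C^m(\ell+1)k_1\cdots k_m$, where $C$ is an absolute constant. Then the formula has a quantifier-free equivalent with degrees at most $d^E$ and coefficients of at most $\beta d^E$ bits.

If there is one free variable $Y$, Cauchy's root bound shows that the truth value is constant for $Y>2^{\beta d^E+1}$.

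Put $\pi(X)=\prod_{j=-3}^3(X-j)$. A *standard system* over a commutative ring is a system
$$\pi(z_a)+h_a(z_1,\dots,z_M)=0\quad(1\le a\le M),\qquad \deg h_a\le6 .$$

**Fact B.** The leading monomials $z_a^7$ are pairwise coprime. So the quotient algebra is free of rank $\Delta=7^M$, with basis the monomials whose exponents are all at most 6. This has the following standard consequences [CLO, Chapters 2 and 4].

- Over an algebraically closed field there are $\Delta$ solutions, counted with multiplicity. A solution with nonsingular Jacobian is *simple*, that is, of multiplicity one.
- The trace and determinant of multiplication by $g$ are the sum and product of $g(s)$ over the multiset of solutions.
- Over $\mathbb Z$, all coordinates of complex solutions are algebraic integers. The equation of a largest coordinate bounds their moduli by $\|\pi\|+\max_a\|h_a\|$.

In Sections 3 and 4, "poly" means $L^{O(w)}$.

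## 3. From a sentence to a compact game

A *game* is a real polynomial $f$ whose variables are split into consecutive groups, called *moves*. Players Max and Min alternately choose the moves, with every variable in $[-1,1]$. The *value* $V$ is the corresponding nested maximum and minimum of $f$.

Negating the sentence if necessary, assume its last block is existential. The usual auxiliary variables (see [SŠ]) put it in the form
$$Q_1x_1\cdots Q_wx_w\quad g(x_1,\dots,x_w)=0,$$
with $\deg g\le4$ and blocks of size at most $k=L^{O(1)}$. The next reduction is related to the bounded normal forms of [SŠ]. We need it uniformly in $w$.

**Proposition 4.** In time poly one can construct a circuit for a game $f$ with integer coefficients, $b=w+1$ moves and $n=L^{O(1)}$ variables, such that $V>0$ if the sentence is true and $V<0$ if it is false.

*Proof.* Let $A_i$ be the set of $(x_1,\dots,x_i)$ that satisfy the formula with its first $i$ blocks removed. Define continuous functions, with last argument in $(0,1]$, as follows. Put $v_w(x,\varepsilon)=\varepsilon-g(x)^2$. If $Q_i=\exists$, put
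$$v_{i-1}(x,\delta)=\max_{|y|_\infty\le1/\delta}\ \min_{\delta^{N_i}\le\varepsilon\le\delta}v_i(x,y,\varepsilon).$$
If $Q_i=\forall$, exchange max and min. We choose the integers $N_i$ by downward induction so that the following holds.

$(*)$ For each $x$ and all sufficiently small $\varepsilon>0$, the number $v_i(x,\varepsilon)$ is positive if $x\in A_i$ and negative otherwise.

This is clear for $i=w$. Suppose it holds for $i$, and that $\{v_i>0\}$ and $\{v_i<0\}$ have quantifier-free descriptions of degree at most $d_i$, where $d_w=8$. By symmetry assume $Q_i=\exists$.

For $0<\eta\le\delta\le1$, define $W(x,\delta,\eta)$ like $v_{i-1}$, with $\eta$ in place of $\delta^{N_i}$. By Fact A, the sets $\{W>0\}$ and $\{W<0\}$ have descriptions of degree at most $e_i=d_i^{L^{O(1)}}$. Take $N_i=e_i+1$ and $d_{i-1}=e_iN_i$. All these numbers are at most $2^{\mathrm{poly}}$.

If $x\in A_{i-1}$, a fixed witness $y$ shows that $v_{i-1}(x,\delta)>0$ for small $\delta$.

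Suppose $x\notin A_{i-1}$. For each $\delta$, the open sets $\{y:v_i(x,y,\varepsilon)<0\}$, for $0<\varepsilon\le\delta$, cover the cube $|y|_\infty\le1/\delta$. By compactness, $W(x,\delta,\eta)<0$ for all sufficiently small $\eta$.

Now let $P(\delta,\eta)$ be any nonzero real polynomial of degree at most $e_i$. Choose its term with least $\eta$-exponent and, among those, least $\delta$-exponent. This term determines the sign of $P$ when $\delta$ is small and $\eta$ is then sufficiently small. Since $N_i>e_i$, it also determines the sign of $P(\delta,\delta^{N_i})$ for small $\delta$. Apply this to the polynomials describing $\{W<0\}$, with $x$ fixed. We get $v_{i-1}(x,\delta)<0$ for small $\delta$, which proves $(*)$.

Apply Fact A to the formulas $v_0(1/Y)>0$ and $v_0(1/Y)<0$. It gives an explicit $\varepsilon_0=2^{-2^{\mathrm{poly}}}$ at which $v_0$ already has its eventual sign. Parametrize the choices by
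$$x_i=u_i/\varepsilon_{i-1},\qquad \varepsilon_i=\varepsilon_{i-1}^{N_i}+s_i^2\,(\varepsilon_{i-1}-\varepsilon_{i-1}^{N_i}),$$
with $s_i$ and all entries of $u_i$ in $[-1,1]$. The moves are $u_1;\ (s_1,u_2);\ \dots;\ (s_{w-1},u_w);\ s_w$.

The payoff $\varepsilon_w-g(x)^2$ is computed by poly operations, dividing only by quantities that are positive on the cube. Carry numerators and positive denominators separately, and let $f$ be the final numerator. It has the same sign as the payoff, and taking signs commutes with max and min. ∎

## 4. From a game to one finite system

### 4.1 The value is a critical value

Consider a game $f$ with $b$ moves and at most $n$ variables. Take the complete rooted tree of depth $b$ in which every inner node has $n+1$ children. Give each node of depth $i\ge1$ its own copy of the variables of move $i$. Each leaf $\ell$ then determines a full play $u^\ell$. Give the leaf a weight $\lambda_\ell$, and put $\mathcal L=\sum_\ell\lambda_\ell f(u^\ell)$. Consider the equations
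$$\sum_\ell\lambda_\ell=1,\qquad f(u^\ell)=c\ \text{ for all leaves }\ell,\qquad (1-v^2)\frac{\partial\mathcal L}{\partial v}=0\ \text{ for all node variables }v.\tag{1}$$

**Lemma 5.** The set of $c$ for which (1) has a real solution is finite and contains $V$.

*Proof.* Given a solution, freeze the node variables that equal $\pm1$. The solution is a critical point of $\mathcal L$ on the affine space defined by these frozen values and $\sum\lambda_\ell=1$. Its critical value is $c$. There are finitely many such affine spaces, and a polynomial has finitely many critical values. This proves finiteness.

Let $V_i(x)$ be the value when the first $i$ moves are fixed to an arbitrary real vector $x$. This function is locally Lipschitz. Its Clarke subdifferential $\partial V_i(x)$ is the convex hull of the limits of gradients at points of differentiability tending to $x$. It is nonempty and compact, and for every direction $e$,
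$$\liminf_{t\downarrow0}\frac{V_i(x+te)-V_i(x)}t\ \ge\ \min_{\xi\in\partial V_i(x)}\langle\xi,e\rangle .\tag{2}$$
These facts hold for all locally Lipschitz functions [Cla, Proposition 2.1.2 and Theorem 2.5.1].

A *certificate at $x$* is a solution of (1) for the remaining game with $c=V_i(x)$, nonnegative weights, and node variables in $[-1,1]$. Its *slope* is $\sum_\ell\lambda_\ell\nabla_xf(x,u^\ell)$. We prove by downward induction that every element of $\partial V_i(x)$ is the slope of a certificate at $x$. The case $i=0$, where $x$ is the empty vector, gives the lemma.

For $i=b$ the tree is a single leaf and the claim is trivial. Let $i<b$. Define a *thin* certificate in the same way, except that the root has just one child.

First suppose $V_i$ is differentiable at $x$, with gradient $\xi$, and let $y$ be an optimal next move. We claim that some $(\xi,\eta)\in\partial V_{i+1}(x,y)$ has $\eta_a=0$ whenever $|y_a|<1$. (This one-step rule is familiar in nonsmooth optimization; compare [Pau].)

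Changing signs if necessary, assume Max moves. Let $d$ be any direction for $x$, and let $e$ be a direction for $y$ supported on the coordinates with $|y_a|<1$. For small $t>0$,
$$V_{i+1}(x+td,y+te)\le V_i(x+td)=V_{i+1}(x,y)+t\langle\xi,d\rangle+o(t).$$
Let $\mathcal K$ be the projection of $\partial V_{i+1}(x,y)$ onto the coordinates of $x$ and these coordinates of $y$. By (2), the minimum of $\langle\cdot,(d,e)\rangle$ on $\mathcal K$ is at most $\langle(\xi,0),(d,e)\rangle$, for all $(d,e)$. Since $\mathcal K$ is compact and convex, separation gives $(\xi,0)\in\mathcal K$. This proves the claim.

By induction, $(\xi,\eta)$ is the slope of a certificate at $(x,y)$. Label its root by $y$ and attach it below a new root. The new equations are $(1-y_a^2)\eta_a=0$, and they hold. So $\xi$ is the slope of a thin certificate at $x$.

Weights and node variables range over a compact set, and $V_i$ is continuous. Hence, at any $x$, every limit of gradients is the slope of a thin certificate. By Carathéodory's theorem, every element of $\partial V_i(x)$ is a convex combination of $n+1$ such limits. Join the corresponding thin certificates at the root, and multiply their weights by the convex coefficients. The result is the required certificate. ∎

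### 4.2 A finite set of moves

Return to the game of Proposition 4. Call its scalar variables $t_1,\dots,t_n$, in order of play. Let $V(t_1,\dots,t_j)$ be the value with the first $j$ of them fixed. Put $\sigma_j=1$ if Max chooses $t_j$, and $\sigma_j=-1$ otherwise.

**Proposition 6.** In time poly one can construct circuits for a standard system over $\mathbb Z$ that is divided into $n$ stages. Stage $j$ has unknowns $z^{(j)}$, which include $t_j$. Its equations involve only $z^{(j)}$ and $x=(t_1,\dots,t_{j-1})$. For every real solution of the stages before $j$:

- (a) stage $j$ has a real solution;
- (b) its Jacobian with respect to $z^{(j)}$ is nonsingular at every real solution;
- (c) if $\sigma_jV(x)>0$, it has a real solution with $|t_j|\le1$ and $\sigma_jV(x,t_j)>0$.

*Proof.* Write (1) for the game that remains after $t_1,\dots,t_j$. Add the equation $\Gamma c=\sigma_j$, where $\Gamma>0$ is a parameter. The tree has at most $(n+1)^b=\mathrm{poly}$ leaves. Introduce one unknown for each circuit gate, so that all equations have degree at most two.

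Let $z^{(j)}$ consist of $t_j$, $c$, the node variables, the weights and the gate variables. Let $E_j$ be $t_j^2$ times the sum of the squares of these equations. Then $E_j\ge0$, and $E_j$ has degree at most 6 in $(x,z^{(j)})$. With a second parameter $Z>0$, stage $j$ is
$$\pi(v)+Z\,\frac{\partial E_j}{\partial v}=0\qquad(v\in z^{(j)}).$$
These are the critical equations of $\Phi+ZE_j$, where $\Phi=\sum_{v}\int_0^v\pi$. Since $\Phi$ is coercive, a minimum exists. This gives (a).

We show that (b) and (c) hold for every sufficiently large $\Gamma$ and then every sufficiently large $Z$. The earlier stages have finitely many solutions, so we may fix $x$.

*Proof of (b).* By Fact B over $\mathbb R[Z]$, the product of the Jacobian determinant over all complex solutions of stage $j$ is a polynomial in $Z$. It is nonzero at $Z=0$, because $\pi$ has simple roots. So it is nonzero for large $Z$.

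*Proof of (c).* Assume $\sigma_jV(x)>0$. Consider the semialgebraic set of pairs $(t_j,c)$ for which (1) is solvable. By Lemma 5 it has finitely many points over each $t_j$, so its dimension is at most one. Hence only finitely many $c$ have infinitely many $t_j$ over them. For large $\Gamma$, therefore, $t_j$ takes only finitely many values on the real zero set of $E_j$.

One of these values $t^*$ satisfies $|t^*|<1$ and $\sigma_jV(x,t^*)>0$. If $\sigma_jV(x,0)>0$, take $t^*=0$. Otherwise note that, for large $\Gamma$,
$$\max_{|t|\le1}\sigma_jV(x,t)=\sigma_jV(x)>1/\Gamma.$$
The intermediate value theorem gives $t^*\in(-1,1)$ with $V(x,t^*)=\sigma_j/\Gamma$. Lemma 5 then gives a zero of $E_j$ with $t_j=t^*$.

In either case let $z^*$ be a zero of $E_j$ with $t_j=t^*$. Choose a closed interval $I\subset(-1,1)$ centered at $t^*$, on which $\sigma_jV(x,\cdot)>0$ and which contains none of the other finitely many values. Let $z_Z$ minimize $\Phi+ZE_j$ subject to $t_j\in I$. Then
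$$\Phi(z_Z)+ZE_j(z_Z)\le\Phi(z^*).$$
As $Z\to\infty$, the points $z_Z$ stay bounded and $E_j(z_Z)\to0$. So their $t_j$-coordinates tend to $t^*$. For large $Z$ the minimizer is interior, hence critical. This proves (c).

*Explicit parameters.* Choose $\Gamma_1,Z_1,\Gamma_2,Z_2,\dots$ in this order. Let $\mathrm{Good}_j(\Gamma,Z)$ say that (b) and (c) hold for all real solutions of the earlier stages. It is a first-order formula with $O(1)$ blocks of size poly and $O(w)$ blocks of size $L^{O(1)}$. The latter express the two signs of $V$. The exponent $E$ of Fact A is therefore poly.

Apply Fact A first to $\exists Z_0\,\forall Z>Z_0\ \mathrm{Good}_j(\Gamma,Z)$, and then to $\mathrm{Good}_j(\Gamma_j,Z)$. Each holds for all large values of its free variable. So there is $\kappa=\mathrm{poly}$, independent of $j$, with this property: if the earlier parameters have at most $\beta\geq 1$ bits, every value at least $2^{\beta2^{\kappa-1}}$ works for the next one. We may thus take the $i$-th parameter to be $2^{2^{i\kappa}}$, which has a circuit of size poly. ∎

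Let $\mathcal R$ be the set of real solutions of the whole system. The Jacobian is block triangular, so by (b) all of them are simple. Consider the sentence
$$Q'_1s^1\in\mathcal R\ \cdots\ Q'_bs^b\in\mathcal R\qquad f(t(s^b))>0.\tag{3}$$
Here $Q'_i$ is $\exists$ if Max makes move $i$, and $\forall$ otherwise. The range of $s^i$ is restricted by two conditions:

- $s^i$ agrees with $s^{i-1}$ on all stages belonging to earlier moves;
- $|t_j(s^i)|\le1$ for each variable $t_j$ of move $i$.

**Lemma 7.** Sentence (3) is true if $V>0$ and false if $V<0$.

*Proof.* Suppose $V>0$. Max keeps the value of the current position positive. On his turn he applies (c) to each variable of his move, and then uses (a) to extend to an element of $\mathcal R$. A permitted choice by Min cannot lower the value. So any completed play has $f>0$. If $V<0$, Min keeps the value negative in the same way. ∎

## 5. Names, and the proof of Theorem 1

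From now on "poly" means polynomial in the size of the input to the construction at hand.

Fix a standard system over $\mathbb Z$ whose real solutions are simple, and integer *test polynomials* $\varphi_1,\dots,\varphi_m$, all given by circuits. Let $\mathcal S$ be the multiset of its $\Delta=7^M$ complex solutions. It is invariant under conjugation. Put $K=M+m$, and let $H$ be the least power of two with $H\ge100K\Delta^2$.

Choose $H'$ uniformly from $\{1,\dots,H\}$, and set $\omega=H+\mathrm iH'$. Define
$$G_k^+(s,s')=\begin{cases}\omega\,(s_k-s'_k)&k\le M,\\ \omega\,\varphi_{k-M}(s)&M<k\le K.\end{cases}$$
Define $G_k^-$ in the same way with $\bar\omega$. Then $G_k^-(s,s')$ is the conjugate of $G_k^+(\bar s,\bar s')$. Call $\omega$ *good* if every value $G=G_k^\pm(s,s')$, for $s,s'\in\mathcal S$, satisfies $|\mathrm{Re}\,G|\ge|G|/(6H)$. Put
$$\ell_k^\pm(s)=\sum_{s'\in\mathcal S}\operatorname{sgn}\mathrm{Re}\,G_k^\pm(s,s')\ \in\{-\Delta,\dots,\Delta\}.$$

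**Lemma 8.** The number $\omega$ is good with probability at least $0.99$. If it is good, then for $s,s'\in\mathcal S$:

1. for $k\le M$, we have $\ell_k^+(s)=\ell_k^+(s')$ if and only if $s_k=s'_k$;
2. $s$ is real if and only if $\ell^+(s)=\ell^-(s)$;
3. if $s$ is real, then $\ell^+_{M+k}(s)=\Delta\operatorname{sgn}\varphi_k(s)$.

*Proof.* Let $\zeta=x+\mathrm iy\neq0$, so that $\mathrm{Re}(\omega\zeta)=Hx-H'y$. If $|y|<|\zeta|/2$, this has modulus at least $|\zeta|/4$ for every $H'$. Otherwise its modulus is below $|\zeta|/4$ for at most one $H'$. Also $|\zeta|/4\ge|\omega\zeta|/(6H)$. A union bound over the $K\Delta^2$ values of $G^+$ gives the probability. The values of $G^-$ are their conjugates.

If $s_k\ne s'_k$, goodness lets us assume $\mathrm{Re}(\omega s_k)>\mathrm{Re}(\omega s'_k)$. Each summand of $\ell_k^+(s)$ is then at least the corresponding summand of $\ell_k^+(s')$. The summand indexed by $s'$ is strictly larger. This proves item 1.

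Next, $\ell^-(s)=\ell^+(\bar s)$, so item 2 follows from item 1. Item 3 holds because $\mathrm{Re}\,\omega>0$. ∎

Call $\ell^+(s)$ the *name* of $s$. It has poly bits. Let $\mathcal O$ be the set of names of real solutions. The following is proved in Section 6.

**Proposition 9.** Suppose we are given the system, the tests, a good $\omega$, and a Boolean circuit with oracle gates for $\mathcal O$. Then the number of inputs accepted by the circuit can be computed in randomized polynomial time with a fixed $\mathsf C_2\mathsf P$ oracle, with error at most $0.01$.

*Proof of Theorem 1.* Apply Propositions 4 and 6. Take as tests $f$ and the polynomials $1-t_j^2$. Choose $\omega$, and suppose it is good.

By Lemma 8, all conditions in (3) can be read from names. So (3) becomes a quantified Boolean sentence with $b=w+1$ blocks of at most $N$ bits. Its matrix is a circuit of size at most $N$ with oracle gates for $\mathcal O$, where $N=L^{O(w)}$.

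We now use the first half of Toda's argument, keeping track of $b$. Write $\forall$ as $\neg\exists\neg$. By Valiant and Vazirani [VV], one can sample an affine subspace of $\mathbb F_2^N$ that meets any given nonempty set in exactly one point with probability $\Omega(1/N)$. Sample $q=O(bN^2)$ independent subspaces $U_1,\dots,U_q$.

There is one witness set for each quantifier and each assignment to the earlier variables, so there are at most $b2^{bN}$ of them. With probability at least $0.99$, every nonempty witness set meets some $U_j$ in exactly one point. In that event, throughout the sentence,
$$\neg a\equiv1+a,\qquad \exists y\,a(y)\equiv1+\prod_{j=1}^q\Bigl(1+\sum_{y\in U_j}a(y)\Bigr)\pmod2 .$$

Suppose $a(y)$ is the parity of the number of auxiliary inputs accepted by an oracle circuit of size $S$. Then the right-hand sides have the same form, with circuits of size $O(q(S+N^2))$. After $b$ rounds, the truth value of (3) is the parity of the number of inputs accepted by one oracle circuit of size $(bN)^{O(b)}=L^{O(w^2)}$.

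Compute this number by Proposition 9. By Lemma 7 and Proposition 4, its parity decides the sentence. The total error is at most $0.03$. ∎

## 6. Counting by interpolation

We need four lemmas. We use $\mathsf{FP}^{\#\mathsf P}=\mathsf{FP}^{\mathsf{PP}}$, which relativizes, and Toda's inclusion $\mathsf{PH}\subseteq\mathsf P^{\mathsf{PP}}$.

### 6.1 Modular sums and products

**Lemma 10.** Let $p$ be an odd prime, given in binary. Let $a(y),c(y)\in\mathbb Z[\mathrm i]/(p)$ be computable in polynomial time, where $y$ ranges over strings of polynomial length. Then
$$\sum_ya(y),\qquad\prod_yc(y),\qquad\sum_ya(y)\prod_{y'\ne y}c(y')$$
are computable in $\mathsf{FP}^{\mathsf{PP}}$.

*Proof.* The ring is a field or a product of two fields. A splitting, and a generator $\gamma$ of each multiplicative group, can be found with a $\mathsf{PH}$ oracle. So we may work in a field $F$. Sums are computed coordinatewise by counting.

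For the product, first test for a zero factor. If there is none, use discrete logarithms as in [BCH]. The integer $\sum_y\log_\gamma c(y)$ is the number of triples $(y,j,j')$ with $0\le j'<j<|F|-1$ and $\gamma^j=c(y)$.

For the third expression, count the zeros of $c$. With no zeros it equals $\prod c(y)\cdot\sum a(y)/c(y)$. With one zero, which we can find, only one summand survives. With more it is zero. ∎

### 6.2 Signs from residues

**Lemma 11.** Let $X$ be an integer determined by the input, with $|X|\le2^{2^\beta}$ for a known $\beta=\mathrm{poly}$. Suppose that for every prime $p>2^\beta$,
$$X\equiv\sum_y\psi(p,y)\pmod p,$$
where $y$ has polynomial length and $\psi\in\mathsf{FP}^{\mathsf{PP}}$. Then $\operatorname{sgn}X$ can be computed in randomized polynomial time with a $\mathsf C_2\mathsf P$ oracle, with exponentially small error.

*Proof.* Assume $\beta\ge10$. Let $\Pi$ be the product of the primes in $(2^\beta,2^{2\beta}]$. Put $\theta=X/\Pi$ and $J=2^{2\beta+1}$. Chebyshev's bounds give $|\theta|\le1/32$ and $\Pi\le2^J$.

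By Lemma 10, $h_p=(\Pi/p)^{-1}\bmod p$ is computable in $\mathsf{FP}^{\mathsf{PP}}$. For any $U\subseteq\{0,\dots,J\}$, the Chinese remainder theorem gives
$$\theta_U:=\sum_{i\in U}2^i\theta\ \equiv\ \sum_{i\in U}\sum_{p\mid\Pi}\sum_y\frac{(2^ih_p\psi(p,y))\bmod p}{p}\pmod1 .$$
Suppose $U$ is given by a polynomial-size membership circuit. Truncate each fraction to polynomially many bits. Then one $\#\mathsf P^{\mathsf{PP}}$ query gives $\theta_U$ modulo 1 to within $1/1000$.

Write $\langle x\rangle$ for the distance from $x$ to $\mathbb Z$. For $j\le J$ we construct a test that says "small" if $|2^j\theta|\le1/32$, and says "large" with high probability if $|2^j\theta|\ge1/4$.

In the first case, $\langle\theta_U\rangle\le1/16$ for every $U\subseteq\{0,\dots,j\}$.

In the second case, call $i\le j$ *big* if $\langle2^i\theta\rangle\ge1/4$. The number $k$ of big indices is at least one. Along a run of other indices $\langle2^i\theta\rangle$ doubles at each step, so each run has total less than $1/2$. Hence $\sum_{i\le j}\langle2^i\theta\rangle\le3k/2$.

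Using a random affine hash, put the indices $i\le j$ into $U$ pairwise independently. Let the inclusion probability $\rho$ be the power of two with $1/(48k)<\rho\le1/(24k)$. Condition on a given big index being chosen. By Markov's inequality, with probability at least $1/2$ the values $\langle2^i\theta\rangle$ of the other chosen indices total at most $1/8$. These events are disjoint for different big indices. So $\langle\theta_U\rangle\ge1/8$ with probability at least $k\rho/2>1/96$.

The test tries each of the polynomially many possible rates repeatedly. It says "large" if some computed distance exceeds $3/32$.

Assume no test errs. If the test at $J$ says "small", then $X=0$. Otherwise, since the test at 0 says "small", binary search finds $j$ with answer "small" at $j$ and "large" at $j+1$. Then $1/64<|2^j\theta|<1/4$, and the query $U=\{j\}$ reveals the sign. ∎

### 6.3 A rational sign function on complex sectors

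**Lemma 12.** Given $\beta,\beta'$ in unary and $H\ge2$ in binary, one can construct in polynomial time circuits for $R_0,R_1\in\mathbb Z[X]$ with the following property. Suppose $X=0$, or
$$2^{-2^\beta}\le|X|\le2^{2^\beta}\quad\text{and}\quad|\mathrm{Re}\,X|\ge|X|/(6H).$$
Then $R_0(X)\ne0$ and $|R_1(X)/R_0(X)-\operatorname{sgn}\mathrm{Re}\,X|\le2^{-2^{\beta'}}$.

*Proof.* We use the classical scaled Newton iteration. For $0<c\le1$ put $T_c(X)=2cX/(c^2+X^2)$. This function is odd and maps the right half-plane holomorphically into itself. It maps $[c^2,1]$ into $[c,1]$.

Divide $X$ by $2^{2^\beta}$, and apply $T_c$ for $c=2^{-2^\beta},2^{-2^{\beta-1}},\dots,2^{-1}$ in turn. By oddness we may assume $\mathrm{Re}\,X>0$. The composition sends $|X|$ into $[1/2,1]$.

The hyperbolic distance from $X$ to $|X|$ in the right half-plane is $O(\log H)$. By the Schwarz–Pick lemma, the image $Y$ of $X$ is within distance $O(\log H)$ of 1. Equivalently, $|(1-Y)/(1+Y)|\le1-H^{-O(1)}$. Each application of $T_1$ squares this ratio, so $\beta'+O(\log H)$ further steps suffice.

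With $C=1/c$, one step replaces $(R_1,R_0)$ by $(2CR_1R_0,\ R_0^2+C^2R_1^2)$. The new denominator could vanish only if $R_1/R_0=\pm\mathrm ic$, which does not occur. ∎

### 6.4 Interpolating symmetric functions of the solutions

Let $\mathcal E=\{-3,\dots,3\}^M$, so $|\mathcal E|=\Delta$. Let $\Psi$ be a moderate polynomial over $\mathbb Z[\mathrm i]$ in vector variables $(z_e)_{e\in\mathcal E}$, each of length $M$. Suppose $\Psi$ is invariant under permutations of $\mathcal E$, so that $\Psi(\mathcal S)$ is well defined. Let $d=2^{\mathrm{poly}}$ be a known bound on its degree.

**Lemma 13.** $\Psi(\mathcal S)$ is a Gaussian integer of modulus at most $2^{2^{\mathrm{poly}}}$. There are vectors $\tilde z_e(\tau)\in\mathbb Z[1/30][\tau]^M$, evaluable modulo any prime $p>5$ in polynomial time given $e$, and a known $\beta=\mathrm{poly}$, such that for all primes $p>2^\beta$,
$$\Psi(\mathcal S)\equiv-\sum_{a\in\mathbb F_p^*}\Bigl(\sum_{j=0}^da^{-j}\Bigr)\,\Psi\bigl((\tilde z_e(a))_{e\in\mathcal E}\bigr)\pmod p.\tag{4}$$

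*Proof.* Consider the standard system $F=(\pi(z_a)+\tau h_a(z))_{a\le M}$ over $\mathbb Z[\tau]$. Each reduction of a power $z_a^7$ lowers the degree in $z$ and introduces at most one factor $\tau$. So the trace of multiplication by a monomial $\mu$ is a polynomial in $\tau$ of degree at most $\deg\mu$.

In characteristic zero, the symmetric polynomials in vector variables are generated, as a graded algebra, by the power sums $\sum_e\mu(z_e)$ [Wey, Chapter II]. By Fact B, there is therefore $P\in\mathbb Q(\mathrm i)[\tau]$ of degree at most $d$ that gives the value of $\Psi$ on the solutions of $F$. This holds both for indeterminate $\tau$ and for every complex value of $\tau$.

In particular $P(1)=\Psi(\mathcal S)$. This is an algebraic integer in $\mathbb Q(\mathrm i)$, hence a Gaussian integer. Fact B gives the size bound.

At $\tau=0$ the solutions are the points $e\in\mathcal E$, and the Jacobian $F'$ is invertible there over $\mathbb Z[1/30]$. Start with $z=e$ and with $W$ equal to that inverse. Repeat the Newton step
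$$z\leftarrow z-WF(z),\qquad\text{then}\qquad W\leftarrow W\,(2I-F'(z)W).$$
If $F(z)\equiv0$ and $F'(z)W\equiv I$ modulo $\tau^k$ before a step, then both congruences hold modulo $\tau^{2k}$ after it. The iterates thus converge to a power series solution with constant term $e$. These $\Delta$ solutions are distinct, so they are all the solutions for indeterminate $\tau$.

Let $\tilde z_e$ be the iterate after $\lceil\log_2(d+1)\rceil$ steps. It is computed by polynomially many ring operations. The polynomial $\tilde P=\Psi((\tilde z_e)_e)$ has degree at most $2^{\mathrm{poly}}$, and $\tilde P\equiv P\pmod{\tau^{d+1}}$. Hence $P(1)$ is the sum of the coefficients of $\tau^0,\dots,\tau^d$ in $\tilde P$.

If $p-1>\max(d,\deg\tilde P)$, interpolation on $\mathbb F_p^*$ gives the coefficient of $\tau^j$ as $-\sum_a\tilde P(a)a^{-j}$. Summing over $j\le d$ proves (4). ∎

### 6.5 Proof of Proposition 9

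**Step 1: membership in $\mathcal O$ as a sum.** The Lagrange basis polynomial
$$\delta(X)=\prod_{j=1}^{2\Delta}(1-X^2/j^2)$$
equals 1 at 0 and vanishes at the other integers in $[-2\Delta,2\Delta]$. Real solutions are simple and have distinct names. So Lemma 8 gives, for $\nu\in\{-\Delta,\dots,\Delta\}^K$,
$$\mathbf 1_{\mathcal O}(\nu)=\sum_{s\in\mathcal S}\ \prod_{k,\pm}\delta\bigl(\ell_k^\pm(s)-\nu_k\bigr).\tag{5}$$

**Step 2: rational approximation.** Each value $G_k^\pm(s,s')$ is an algebraic integer. Its at most $2\Delta^2$ Galois conjugates are values of the same form, all of modulus at most $2^{2^{\mathrm{poly}}}$. A nonzero algebraic integer has norm of modulus at least one. So every nonzero value has modulus between $2^{-2^\beta}$ and $2^{2^\beta}$, for some $\beta=\mathrm{poly}$. As $\omega$ is good, Lemma 12 applies to all these values.

The right side of (5) is a moderate polynomial in the numbers $\operatorname{sgn}\mathrm{Re}\,G_k^\pm(s,s')$. It is therefore $2^{2^{\mathrm{poly}}}$-Lipschitz, in the maximum norm, on the polydisc of radius 2. Replace each sign by $R_1(G)/R_0(G)$. For any prescribed $\eta=2^{-\mathrm{poly}}$, a suitable $\beta'=\mathrm{poly}$ makes the resulting error in (5) at most $\eta$.

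**Step 3: clearing denominators.** Define the following polynomials in $(z_e)_{e\in\mathcal E}$:
$$D=\prod_{k,\pm,e,e'}R_0\bigl(G_k^\pm(z_e,z_{e'})\bigr),\qquad \Lambda^\pm_{k,e}=D\sum_{e'}\frac{R_1(G_k^\pm(z_e,z_{e'}))}{R_0(G_k^\pm(z_e,z_{e'}))}.$$
Let $\hat\delta(X,Y)=\prod_{j=1}^{2\Delta}(j^2Y^2-X^2)$, so that $\hat\delta(X,Y)/\hat\delta(0,Y)=\delta(X/Y)$. Put
$$B=\hat\delta(0,D)^{2K},\qquad I_1(\nu)=\sum_e\prod_{k,\pm}\hat\delta\bigl(\Lambda^\pm_{k,e}-\nu_kD,\ D\bigr),\qquad I_0(\nu)=B-I_1(\nu).$$
For a malformed query $\nu$, put $I_1(\nu)=0$ instead.

The polynomials $B$, $I_0(\nu)$ and $I_1(\nu)$ are symmetric and moderate. On $\mathcal S$ the factors of $D$ are nonzero and come in conjugate pairs, so $B(\mathcal S)>0$. By Step 2, the value of $I_1(\nu)/B$ on $\mathcal S$ is within $\eta$ of $\mathbf 1_{\mathcal O}(\nu)$.

**Step 4: the count.** Suppose the Boolean circuit has $r$ oracle gates. An input $y$ and a list of proposed answers $\alpha\in\{0,1\}^r$ determine the queries $\nu^1,\dots,\nu^r$ and the output in polynomial time. Put
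$$A=\sum_{(y,\alpha)\text{ accepting}}\ \prod_{j=1}^rI_{\alpha_j}(\nu^j).$$
For each $y$, exactly one $\alpha$ agrees with $\mathcal O$ on all its queries. So the value of $A/B^r$ on $\mathcal S$ differs from the number of accepted inputs by at most $2^{|y|+r}((1+\eta)^r-1)$. Choose $\eta$ to make this less than $1/4$.

For an integer $u$ with $0\le u\le2^{|y|}$, the count then exceeds $u$ exactly when
$$X_u:=\mathrm{Re}\,\Psi_u(\mathcal S)>0,\qquad\text{where }\ \Psi_u=2A-(2u+1)B^r.$$
The polynomial $\Psi_u$ is symmetric and moderate. By binary search, it suffices to find the signs of polynomially many integers $X_u$.

**Step 5: the number of counting levels.** Apply (4) to $\Psi_u$. Fix $p$ and $a$, and substitute $z_e=\tilde z_e(a)$.

- Each $z_e$ is computable in polynomial time from $e$. So is each value $R_0(G_k^\pm(z_e,z_{e'}))$ and $R_1(G_k^\pm(z_e,z_{e'}))$, given its indices.
- Lemma 10 computes $D$ and any specified $\Lambda^\pm_{k,e}$ in $\mathsf{FP}^{\mathsf{PP}}$.
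- Once two ring elements $X,Y$ have been written down, Lemma 10 computes $\hat\delta(X,Y)$ in $\mathsf{FP}^{\mathsf{PP}}$. These oracle calls follow the previous ones and are not nested inside them.

Thus $B$, and any one summand of $I_1(\nu)$, are computable in $\mathsf{FP}^{\mathsf{PP}}$.

Each factor $I_{\alpha_j}(\nu^j)$ is a sum of at most $\Delta+1$ such terms, with signs. Expand the products of $r$ factors in $A$. Then (4) becomes a single sum. Its index consists of $a$, $y$, $\alpha$ and $r$ term indices, with one extra term for each $a$ coming from $B^r$. The index has polynomial length.

Each summand is a product of polynomially many $\mathsf{FP}^{\mathsf{PP}}$ values and the geometric sum in (4), which is computable in polynomial time. Taking real parts in $\mathbb Z[\mathrm i]/(p)$ expresses $X_u\bmod p$ in the form required by Lemma 11. That lemma computes $\operatorname{sgn}X_u$ with a $\mathsf C_2\mathsf P$ oracle and exponentially small error.

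All circuits and parameters are included in the queries, so the oracle is one fixed language. This proves Proposition 9 and completes the proof of Theorem 1. ∎
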